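\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\roman*)}}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\K}{\mathbf K}
\newcommand{\M}{\mathbf M}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\cR}{\mathcal R}
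\newcommand{\val}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Algebraic independence in automatic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11B85, 11J85, 37B10. Secondary: 68R15}
\keywords{automatic system, quasi-fixed point, algebraic independence, Mahler's method}

\begin{abstract}
We read the points of $k$-automatic systems as expansions of real numbers in an integer base. For the points that are not themselves automatic, we determine all algebraic relations between the resulting numbers: even over the field generated by the $k$-automatic numbers, every relation follows from linear relations with rational coefficients. No minimality is assumed. For the Thue--Morse system we show that any points with essentially different tails give algebraically independent numbers. We also prove an independence criterion for primitive substitutions of nonconstant length, which characterises their quasi-fixed points arithmetically.
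\end{abstract}

\maketitle

\section*{Introduction}

Fix integers $k,b\geq 2$. The \emph{value} of a bounded integer sequence $x$ is the real number
\[\val{x}=\sum_{n\geq 0}x_nb^{-n}.\]
We call the values of $k$-automatic sequences \emph{automatic numbers}, and write $\M$ for the field they generate. Their arithmetic has been studied since the work of Mahler and Cobham, see \cite[Ch.\ 13]{AS}.

An automatic sequence also generates a dynamical system, its orbit closure under the shift $T$. More generally, a $k$-\emph{automatic system} is a subshift $\tau(X_\varphi)$, where $X_\varphi$ is the subshift of a substitution $\varphi$ of length $k$ and $\tau$ is a coding. All our codings take values in $\Z$. Such a system usually has continuum many points, of which only countably many are automatic. Krawczyk \cite{Kr} identified the automatic ones. They are the codings of the \emph{quasi-fixed points} of $\varphi$, that is, of the solutions of $u=T^c\varphi^p(u)$ with $p\geq1$ and $c\in\Z$. Repeated desubstitution attaches to each point a $k$-adic integer, which we call an \emph{address} (Definition \ref{def:address}). In an infinite minimal system the automatic points are those with rational address.

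This suggests that the remaining points should be transcendental over the automatic ones, and independent of each other unless there is an evident reason to the contrary. We ask whether this is literally true of their values. The closest earlier results are the following.
\begin{itemize}
\item Adamczewski and Bugeaud \cite{AB} proved that an irrational number whose expansion has linear complexity is transcendental. This applies to each single point of an automatic system over the digits $0,\dots,b-1$.
\item For automatic points, the theorems of Nishioka \cite{Ni}, Philippon \cite{Ph}, and Adamczewski and Faverjon \cite{AF17} reduce algebraic relations between values to relations between generating series; see \cite{AF26} for recent work on such values. They require a Mahler equation.
\item Loxton and van der Poorten \cite{LvdP} extended Mahler's method to infinite chains of functional equations, subject to nondegeneracy conditions on the chain.
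\item For Sturmian systems, \emph{linear} independence of the values of different points was obtained by Bugeaud, Kim, Laurent and Nogueira \cite{BKLN} and by Luca, Ouaknine and Worrell \cite{LOW}. The question of algebraic independence is raised in \cite{BKLN}, where it is judged to be out of reach.
\end{itemize}
Our main result is a theorem of Lindemann--Weierstrass type for all nonautomatic points of all $k$-automatic systems.

\begin{introtheorem}[Thm.\ \ref{thm:main}]\label{intro:A}
Let $x_1,\dots,x_m$ be points of (possibly different) $k$-automatic systems, none of them $k$-automatic. Assume one of the following.
\begin{enumerate}
\item The numbers $1,\val{x_1},\dots,\val{x_m}$ are linearly independent over $\Q$.
\item Each $\val{x_j}$ is irrational, and the $x_j$ have addresses with pairwise irrational differences.
\end{enumerate}
Then $\val{x_1},\dots,\val{x_m}$ are algebraically independent over $\M$.
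\end{introtheorem}

Thus the ideal of relations over $\M$ between values of nonautomatic points is generated by rational polynomials of degree one. Automatic points have to be excluded, as the identity
\[\prod_{n\geq0}\bigl(1+b^{-4^n}\bigr)\cdot\prod_{n\geq0}\bigl(1+b^{-2\cdot4^n}\bigr)=\frac{b}{b-1}\]
between two transcendental automatic numbers shows. The case $m=1$ is an arithmetic form of Krawczyk's theorem: a point with irrational value comes from a quasi-fixed point as soon as this value is algebraic over $\M$. In the best known example we can treat all points at once.

\begin{introtheorem}[Thm.\ \ref{thm:TM}]\label{intro:B}
Points $x_1,\dots,x_m$ of the Thue--Morse system have algebraically independent values if and only if no two of them have a common right tail, up to exchanging $0$ and $1$.
\end{introtheorem}

For primitive substitutions of nonconstant length we prove the analogue of the case $m=1$, and a sufficient condition for independence when $m>1$ (Theorem \ref{thm:primitive}). We leave the full analogue of Theorem \ref{intro:A} as Conjecture \ref{conj}.

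The main obstacle is that the desubstitutions of a tuple of points can degenerate at every scale. For instance, two addresses may agree on extremely long intervals, and then the limiting generating series are dependent although the values should not be. We therefore do not try to prove that these series are independent. We show instead that a polynomial relation remains exactly true when the points are replaced by certain approximations built from a finite set of sequences. Differences of consecutive approximations give a tangent vector to the relation, and a finite automaton shows that this vector is defined over $\M$. A separate argument with derivations shows that there can be no such vector.

Several ingredients adapt known ideas. Lemma \ref{lem:pade} uses the usual auxiliary polynomials of Mahler's method, and its formulation is inspired by the proof of the lifting theorem in \cite{AF23}. Derivations are used in the spirit of Ax \cite{Ax}. The automaton of Lemma \ref{lem:leading} is the standard carry automaton, see \cite{Fr}. Lemma \ref{lem:growth} is a Poincar\'e--Perron type estimate based on the Newton polygon of a Mahler equation, see \cite{Ro}.

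\section{Substitutions, addresses and ultrapowers}

\subsection{Words and substitutions}
We follow the conventions of \cite{Kr}. A substitution of length $k$ on a finite alphabet $\A$ is a map $\varphi\colon\A\to\A^k$. It acts on $\A^\Z$ by concatenation, with $\varphi(u_0)$ starting at position $0$, so that $\varphi T=T^k\varphi$. The subshift $X_\varphi$ consists of the sequences all of whose factors occur in words $\varphi^n(a)$. A sequence is $k$-\emph{automatic} if it is a coding of a fixed point of such a substitution. This class is shift invariant and does not change when $k$ is replaced by a power \cite[Sec.\ 1.2]{Kr}.

Sequences are two-sided until the appendix. We also write $\val{w}$ for a finite integer word $w$, padded with zeros. Note that $\val{T^sx}\in b^s\val{x}+\Q$.

\subsection{Addresses}
An element $\kappa$ of the ring $\Z_k$ of $k$-adic integers is \emph{rational} if $q\kappa\in\Z$ for some integer $q\geq1$. One can then take $q$ coprime to $k$.

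\begin{definition}\label{def:address}
Let $\varphi$ be a substitution whose length $K$ is a power of $k$. A sequence $u\in\A^\Z$ has $\varphi$-\emph{address} $\kappa\in\Z_k$ if $u\in T^s\varphi^i(\A^\Z)$ whenever $i\geq 0$ and $s\equiv\kappa\bmod K^i$. In this case we say that every coding of $u$ has \emph{address} $\kappa$.
\end{definition}

Addresses need not be unique. Every $u\in X_\varphi$ has one, since $u=T^c\varphi(u')$ for some $u'\in X_\varphi$ \cite[Sec.\ 1.7]{Kr}. The set $T^s\varphi^i(\A^\Z)$ is closed and depends only on $s\bmod K^i$. Hence a limit of sequences having a $\varphi$-address has a $\varphi$-address. If $u$ has $\varphi$-address $\kappa$, then $T^s\varphi^i(u)$ has $\varphi$-address $s+K^i\kappa$. A $\varphi$-address is also a $\varphi^p$-address.

\begin{lemma}\label{lem:address}
\begin{enumerate}
\item If $x$ has address $\kappa$ and $\rho\in\Z_k$ is rational, then some shift of $x$ has address $\kappa-\rho$.
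\item Finitely many sequences with address $\kappa$ are codings of a single sequence with $\varphi$-address $\kappa$, for a suitable $\varphi$.
\item A sequence with a rational address is $k$-automatic.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x$ be a coding of $u$, which has $\varphi$-address $\kappa$. After replacing $\varphi$ by a power, we may write $\rho=n+c/(1-K)$ with integers $n$ and $0\leq c<K$. Define a substitution $\psi$ on $\A^2$ by letting $\psi(aa')$ be the list of the factors of length two of $\varphi(aa')$ starting at positions $c,\dots,c+K-1$. The two-block map $\iota$ satisfies $\psi\iota=\iota T^c\varphi$, so
\[\psi^i\iota=\iota\, T^{c(1+K+\dots+K^{i-1})}\varphi^i.\]
Thus $T^{-n}\iota(u)$ has $\psi$-address $\kappa-\rho$.

(ii) Pass to powers of equal length and take the product substitution.

(iii) By (i) we may assume that $u=\varphi^i(v^i)$ for all $i$. Pass to a power of $\varphi$ for which the maps sending $a$ to the first and to the last letter of $\varphi(a)$ are idempotent. Letting $i\to\infty$ along a set on which $v^i_{-1}v^i_0$ is constant, we see that $u$ is a fixed point.
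\end{proof}

\begin{remark}\label{rem:normal}
Consider finitely many sequences with given addresses. Apply Lemma \ref{lem:address}, replace $k$ by a power and take a disjoint union of alphabets. After shifting, the sequences become codings of points $u_1,\dots,u_n$ that have addresses with pairwise irrational differences with respect to \emph{one} substitution $\varphi$ of length $k$. There is one point $u_l$ for each class of the original addresses modulo rationals, and its address lies in that class.
\end{remark}

Suppose that $\varphi$ has length $k$ and $u$ has $\varphi$-address $\kappa=\sum_{i}c_ik^i$, where $0\leq c_i<k$. By compactness there are $u^i\in\A^\Z$ such that
\begin{equation}\label{eq:tower}
u^i=T^{c_i}\varphi(u^{i+1}),\qquad u=T^{s(i)}\varphi^i(u^i),\qquad s(i)=\sum_{t<i}c_tk^t.
\end{equation}
Each $u^i$ has a $\varphi$-address. Whenever $u$ and $\kappa$ are given, we fix such a choice.

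\subsection{Quoted results}\label{sec:quoted}
We use the following theorems.
\begin{enumerate}[label=(\alph*)]
\item (Fatou \cite{Fa}.) A power series with bounded integer coefficients is either rational or transcendental over $\Q(Z)$.
\item (Skolem--Mahler--Lech \cite{Le}.) The zero set of a complex linear recurrence sequence is the union of a finite set and finitely many arithmetic progressions.
\item (Adamczewski--Faverjon \cite[Thm.\ 1.7]{AF17}.) Let $f_1,\dots,f_n\in\Q[[Z]]$ be $k$-Mahler functions converging in the open unit disc. If their values at $1/b$ are linearly dependent over $\overline\Q$, then they are linearly dependent over $\Q$.
\item (\cite[Ch.\ VIII, Thm.\ 4.12]{La}.) Two algebraically disjoint extensions of a field, one of which is regular, are linearly disjoint.
\end{enumerate}
Generating series of $k$-automatic sequences are $k$-Mahler functions, and the latter form a ring. So (c) implies that $\M$ is linearly disjoint from $\overline\Q$, that is, $\M$ is a regular extension of $\Q$.

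\subsection{Ultrapowers}
All ultrafilters are nonprincipal ultrafilters on $\N$. We use the following \emph{covering principle}: if every ultrafilter contains a member of a given family of sets, then finitely many members cover all large integers. Otherwise their complements and the cofinite sets would lie in a common ultrafilter.

Given an ultrafilter $\omega$, let ${}^*\R=\R^\N/\omega$ be the ordered field of real sequences modulo equality for almost all $i$, that is, on a set in $\omega$. It contains $\R$, ${}^*\Q$ and ${}^*\Z$. In ${}^*\R$, we write $a=O(a')$ if $|a|\leq C|a'|$ for a real $C$, and $a\asymp a'$ if also $a'=O(a)$. The symbol $o(1)$ denotes an infinitesimal. Put
\[z_i=b^{-k^i},\qquad z=(z_i)_i\in{}^*\R.\]
An element is \emph{moderate} if it is $O(z^{-L})$ for some $L\in\N$, and \emph{negligible} if it is $O(z^L)$ for all $L\in\N$.

Let $\K\subset{}^*\Q$ be the fraction field of the ring of moderate elements of ${}^*\Z$. It contains $\Q(z)$. Real numbers that are linearly independent over $\Q$ remain so over $\K$, as one sees by evaluating a relation at a suitable index. The same therefore holds for algebraic independence.

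Let $\F$ be the field of Laurent series in $\Q((Z))$ that converge in a punctured neighbourhood of $0$. A nonzero $f\in\F$ satisfies $f(z)\asymp z^{\ord f}$. Let $\cR\subset{}^*\R$ be the ring of finite sums $\sum_jw_jf_j(z)$ with $w_j\in\K$ and $f_j\in\F$. All its elements are moderate.

\begin{lemma}\label{lem:pade}
Let $w_1,\dots,w_r\in\K$ be linearly independent over $\Q(z)$ and let $f_1,\dots,f_r\in\F$. If $\sum_jw_jf_j(z)$ is negligible, then all $f_j$ are zero. In particular, $\cR\cong\K\otimes_{\Q(Z)}\F$, and $0$ is the only negligible element of $\cR$.
\end{lemma}
\begin{proof}
We may assume that the $f_j$ are power series and that the $w_j$ lie in ${}^*\Z$ and are $O(z^{-C})$. Fix an integer $L\geq C$ and put $n=rL$. There is a nonzero $Q\in\Q[Z]$ of degree at most $n$ such that the coefficients of $Z^{n+1},\dots,Z^{n+L}$ vanish in every $Qf_j$, since these are $n$ linear conditions on $n+1$ unknowns. Let $P_j$ be the part of $Qf_j$ of degree at most $n$, and scale $Q$ so that all $P_j$ lie in $\Z[Z]$. Then
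\[z^{-n}\sum_jw_jP_j(z)\]
lies in ${}^*\Z$ and is $O(z^{L+1-C})$, so it is zero. By independence, all $P_j$ vanish. Hence $\ord(Qf_j)>n+L$ and $\ord f_j>L$. As $L$ was arbitrary, $f_j=0$.
\end{proof}

By a \emph{derivation} we mean a derivation $\delta\colon\F\to\F$ vanishing on $\Q(Z)$. Its values on a transcendence basis can be prescribed freely, so an element killed by all derivations is algebraic over $\Q(Z)$. By Lemma \ref{lem:pade}, $\delta$ extends to a $\K$-linear derivation of $\cR$.

\section{Values of substituted sequences}

In this section $\varphi$ is a substitution of length $k$ on $\A$. For a coding $\tau$, a letter $a$ and $y\in\A^\Z$, put
\[W_{\tau,a}(i)=\val{\tau\varphi^i(a)},\qquad F_{y,a}(Z)=\sum_{n\geq0,\ y_n=a}Z^n.\]
The sequences $W_{\tau,a}$ are bounded and define elements of $\K$. For integers $0\leq s(i)<k^i$, cutting $\varphi^i(y)$ into blocks gives
\begin{equation}\label{eq:expansion}
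\val{\tau T^{s(i)}\varphi^i(y)}=B(i)+b^{s(i)}\sum_{a\in\A}W_{\tau,a}(i)F_{y,a}(z_i),
\end{equation}
where $B(i)$ is an integer of size $O(z_i^{-1})$. So, for fixed $y$, the left-hand side defines an element of $\cR$ for every ultrafilter.

\begin{definition}\label{def:limit}
Let $u$ be as in \eqref{eq:tower}, let $\omega$ be an ultrafilter, and put $y=\lim_\omega u^i$. The \emph{limit value} of $(\tau,u)$ is
\[V(\tau,u)=\bigl(\val{\tau T^{s(i)}\varphi^i(y)}\bigr)_i\in\cR.\]
\end{definition}

\begin{lemma}\label{lem:exact}
The difference $V(\tau,u)-\val{\tau(u)}$ is negligible. Every polynomial relation over $\Q$ between numbers $\val{\tau_j(u_j)}$ also holds between the limit values $V(\tau_j,u_j)$.
\end{lemma}
\begin{proof}
For each $L$ and almost all $i$, the sequences $y$ and $u^i$ agree on $[0,L]$. Then $T^{s(i)}\varphi^i(y)$ and $u$ agree on $[0,Lk^i]$, which proves the first claim. The polynomial evaluated at the limit values is therefore a negligible element of $\cR$, and Lemma \ref{lem:pade} applies.
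\end{proof}

We need two results on the size of expressions like \eqref{eq:expansion}. The first concerns integer combinations and holds for every ultrafilter.

\begin{lemma}\label{lem:leading}
Let $y\in\A^\Z$, let $\omega$ be an ultrafilter, and suppose that $G=(\val{\tau\varphi^i(y)})_i$ is nonzero in ${}^*\R$. Then
\[G=b^{-n}(\eta+o(1)),\]
where $\eta\in\M\setminus\{0\}$ and $n\in{}^*\Z$ satisfies $n(i)=\sigma k^i+\rho$ for some $\sigma,\rho\in\Q$ and almost all $i$.
\end{lemma}
\begin{proof}
Let $C=\max|\tau|\geq1$. For an index $i$ with $G(i)\neq0$, write $w=\tau\varphi^i(y)$ and define $S_{-1}=0$ and $S_m=bS_{m-1}+w_m$. Then $|b^mG(i)-S_m|\leq C$, so there is a least $m=n(i)$ with $|S_m|>2C$. We have
\begin{equation}\label{eq:carry}
b^{n(i)}G(i)=bS_{n(i)-1}+\val{\tau T^{n(i)}\varphi^i(y)},\qquad C<|b^{n(i)}G(i)|\leq(2b+2)C.
\end{equation}
As $G\in\cR$ is not negligible, $n=O(k^i)$.

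Consider the automaton with states $-2C,\dots,2C$ and a sink. It starts at $0$, and on reading $a$ it moves from $S$ to $bS+\tau(a)$, or to the sink if this number is out of range. Reading $\varphi^i(y)$ from position $0$, it enters the sink at position $n(i)$. Let $h_t$ be the tuple of transition maps of the words $\varphi^t(a)$, $a\in\A$. Since $h_t$ determines $h_{t+1}$, there are $t_0$ and $p\geq 1$ such that $h_{t+p}=h_t$ for $t\geq t_0$.

For $t\leq i$, cut $\varphi^i(y)$ into blocks $\varphi^t(a)$. Let $\varphi^t(a_t)$ be the block containing position $n(i)$, and let $q_t$ be the state in which it is entered. The triple $(a_{t+1},q_{t+1},h_t)$ determines the first subblock in which the sink is reached. So it determines $a_t$, $q_t$ and the digit of $n(i)$ at place $t$ in base $k$. As $t$ decreases from $i$ to $t_0$, the triples $(a_t,q_t,t\bmod p)$ thus follow an orbit of a fixed partial self-map of a finite set.

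The initial triple and $\lfloor n(i)/k^i\rfloor$ are the same for almost all $i$. For these $i$, the digits of $n(i)$ at places $i-1,\dots,t_0$ form a prefix of one ultimately periodic sequence. Hence $n(i)-\sigma k^i$ is bounded for some $\sigma\in\Q$. It has bounded denominator, so it equals a constant $\rho$ for almost all $i$.

The sequence $\lim_\omega T^{n(i)}\varphi^i(y)$ has $\varphi$-address $\lim_\omega n(i)\in\Z_k$, which is rational. By Lemma \ref{lem:address}(iii) and \eqref{eq:carry}, the limit $\eta$ of $b^{n(i)}G(i)$ is nonzero and is the sum of an integer and an automatic number.
\end{proof}

The second result allows real coefficients, but only holds for well chosen ultrafilters. Let $\W$ be the real vector space spanned by the sequences $z_i^nW_{\tau,a}(i)$, where $n\in\Z$, $a\in\A$ and $\tau$ is a coding. A \emph{trigonometric polynomial} is a finite linear combination of sequences $\lambda^i$ with $\lambda\in\mathbf C$, $|\lambda|=1$.

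\begin{lemma}\label{lem:growth}
Let $w\in\W$. Every infinite arithmetic progression contains an infinite progression along which one of the following holds.
\begin{enumerate}
\item $w(i)=O(z_i^L)$ for every $L$.
\item $w(i)=z_i^\sigma c^ii^d(g(i)+o(1))$, where $\sigma\in\Q$, $c>0$, $d\in\N$, and $g$ is a trigonometric polynomial with no zeros on this progression.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i$ range over the given progression, and let $p$ be its difference. We have
\[W_{\tau,a}(i+1)=\sum_{j<k}z_i^j\,W_{\tau,\varphi(a)_j}(i).\]
So all the sequences $w(i+tp)$, $t\geq0$, are combinations of the same finitely many $W_{\tau,a}(i)$, with Laurent polynomials in $z_i$ as coefficients. Consequently
\begin{equation}\label{eq:recurrence}
\sum_{t=0}^rQ_t(z_i)\,w(i+tp)=0
\end{equation}
for some $Q_t\in\R[Z]$, not all zero. Put $\sigma=\liminf\log|w(i)|/\log z_i>-\infty$. If $\sigma=+\infty$, then (i) holds. Otherwise $v(i)=z_i^{-\sigma}w(i)$ is $O(z_i^{-\varepsilon})$ for every $\varepsilon>0$, and is not $O(z_i^{\varepsilon})$ for any $\varepsilon>0$.

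Divide \eqref{eq:recurrence} by $z_i^e$, where $e=\min_t(\ord Q_t+\sigma k^{tp})$. For some $\varepsilon>0$ we get
\[h(i):=\sum_t\gamma_tv(i+tp)=O(z_i^\varepsilon),\]
where the constant $\gamma_t$ is nonzero exactly when $t$ attains the minimum. At least two $\gamma_t$ are nonzero, since otherwise $v$ would be bounded by a positive power of $z_i$. Equating the two exponents shows that $\sigma\in\Q$.

Shifting the index and decreasing $\varepsilon$, we may assume that $\gamma_0\neq0$. The coefficients of $\sum_t\beta_tX^t=1/\sum_t\gamma_tX^t$ grow at most exponentially, so $h'(i)=\sum_t\beta_th(i+tp)$ converges and is $O(z_i^\varepsilon)$. The sequence $v-h'$ satisfies the linear recurrence with coefficients $\gamma_t$, and it is not eventually zero. It is thus a nonzero exponential polynomial on the progression. Its dominant terms give the formula in (ii), with $g$ not eventually zero. The Skolem--Mahler--Lech theorem gives a subprogression on which $g$ has no zeros.
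\end{proof}

\begin{lemma}\label{lem:good}
Let $\Sigma$ be a finite set of integer sequences. Assume that for each $s\in\Sigma$ there is an irrational $\kappa\in\Z_k$ with $s(i)\equiv\kappa\bmod k^i$ for all $i$. Then there is an ultrafilter for which $b^sw\not\asymp w'$ whenever $s\in\Sigma$ and $w,w'\in\W$ are not negligible.
\end{lemma}
\begin{proof}
Suppose not. By the covering principle, all large integers are covered by finitely many sets $I$, on each of which
\[|w(i)|,|w'(i)|\geq z_i^C,\qquad C^{-1}\leq b^{s(i)}|w(i)/w'(i)|\leq C\]
for some $s,w,w',C$. Apply Lemma \ref{lem:growth} successively to the finitely many $w,w'$ that occur. On the final progression, the product of the resulting trigonometric polynomials is almost periodic and not identically zero. Hence there is an infinite subset $J$ with bounded gaps on which all of them are bounded away from zero.

Let $E=I\cap J$ be infinite. Then the corresponding $w,w'$ are in case (ii), and so
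\[s(i)=\sigma k^i+\gamma i+\gamma'\log i+O(1)\qquad(i\in E)\]
with $\sigma\in\Q$ and $\gamma,\gamma'\in\R$. Let $q$ be a denominator of $\sigma$. The integers $m(i)=q(s(i)-\sigma k^i)$ satisfy $m(i)\equiv q\kappa\bmod k^i$. They are not constant on an infinite set, because $\kappa$ is irrational. Therefore $(\gamma,\gamma')\neq(0,0)$.

If $N$ is large and $i<i'$ lie in $E\cap[N,N^2]$, then $m(i)$ and $m(i')$ are $O(N^2)$ and congruent modulo $k^N$, hence equal. Thus $\gamma(i'-i)+\gamma'\log(i'/i)=O(1)$, which forces $i'/i=O(1)$. It follows that the sum of $1/i$ over $E\cap[N,N^2]$ is bounded as $N\to\infty$. But finitely many sets $E$ cover all large elements of $J$, and the same sum over $J\cap[N,N^2]$ tends to infinity. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:separation}
Let $u_0,\dots,u_n$ have $\varphi$-addresses with pairwise irrational differences. There is an ultrafilter with the following property. Let $\delta$ be a derivation, and for each $l$ let $D_l$ be a real linear combination of elements $\delta V(\tau,u_l)$, where $\tau$ varies. If $D_0+\dots+D_n$ is negligible, then every $D_l$ is negligible.
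\end{proposition}
\begin{proof}
Let $s_l$ be the sequence attached to $u_l$ in \eqref{eq:tower}. Apply Lemma \ref{lem:good} to the sequences $s_l-s_{l'}$, $l\neq l'$. By \eqref{eq:expansion}, $D_l$ is a finite sum $b^{s_l}\sum W_{\tau,a}f_{\tau,a}(z)$, where the $f_{\tau,a}$ are convergent real Laurent series. If $D_l$ is not negligible, truncating these series far enough gives $D_l\asymp b^{s_l}w_l$ with $w_l\in\W$ not negligible. So no two of the nonnegligible $D_l$ have the same order of magnitude. If there are any, the sum has the order of magnitude of the largest one and is not negligible.
\end{proof}

\section{Algebraic relations in automatic systems}

We now state the main theorem in its precise form.

\begin{theorem}\label{thm:main}
Let $x_1,\dots,x_m$ be integer sequences with irrational addresses $\kappa_1,\dots,\kappa_m\in\Z_k$. Assume that for each class of $\Z_k$ modulo rationals, the number $1$ and the numbers $\val{x_j}$ with $\kappa_j$ in this class are linearly independent over $\Q$. Then $\val{x_1},\dots,\val{x_m}$ are algebraically independent over $\M$.
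\end{theorem}

Every point of a $k$-automatic system has an address. By Lemma \ref{lem:address}(iii), this address is irrational if the point is not $k$-automatic. So Theorem \ref{thm:main} contains both parts of Theorem \ref{intro:A}. We record two further consequences.

\begin{corollary}
Let $\varphi$ be a substitution of length $k$, and let $x\in\tau(X_\varphi)$ have irrational value. Then $\val x$ is algebraic over $\M$ if and only if $x=\tau(u)$ for a quasi-fixed point $u$ of $\varphi$.
\end{corollary}
\begin{proof}
By Theorem \ref{intro:A}, the value is algebraic over $\M$ if and only if $x$ is $k$-automatic. By \cite[Thm.\ 3.1]{Kr}, the $k$-automatic points of $\tau(X_\varphi)$ are exactly the images of quasi-fixed points.
\end{proof}

\begin{corollary}
Let $\mathcal V$ be the set of values of points of $k$-automatic systems. If $\xi,\xi'\in\mathcal V$ are irrational and $\xi$ is not an automatic number, then $\xi\xi'\notin\mathcal V$. In particular, $\xi^2$ and $1/\xi$ do not lie in $\mathcal V$.
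\end{corollary}
\begin{proof}
Suppose that $\xi\xi'\in\mathcal V$. By Theorem \ref{intro:A} there are $t_1,\dots,t_r$, algebraically independent over $\M$, such that each of $\xi,\xi',\xi\xi'$ lies in $\M$ or in $U=\Q+\sum_j\Q t_j$. We have $\xi\in U\setminus\Q$. If $\xi'\in U$, then $\xi\xi'$ has degree two in the $t_j$. If $\xi'\in\M$, then some $t_j$ has an irrational coefficient in $\xi\xi'$. Both are impossible.
\end{proof}

We begin the proof of Theorem \ref{thm:main} by separating the nonautomatic points from the automatic ones.

\begin{proposition}\label{prop:disjoint}
Let $\xi=(\xi_1,\dots,\xi_m)$ be values of sequences with irrational addresses. Then $\Q(\xi)$ and $\M$ are linearly disjoint over $\Q$.
\end{proposition}
\begin{proof}
By Section \ref{sec:quoted} it suffices to prove algebraic disjointness. Suppose that automatic numbers $\eta=(\eta_1,\dots,\eta_r)$ are algebraically independent over $\Q$ but not over $\Q(\xi)$. Choose $P\in\Q[X,Y]$ with $P(\xi,\eta)=0$ such that $P(\xi,Y)$ is nonzero and of least degree. The real numbers $q_j=(\partial P/\partial Y_j)(\xi,\eta)$ are then not all zero.

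By Remark \ref{rem:normal}, we may assume that the $\xi_j$ are values of codings of $u_1,\dots,u_n$, whose $\varphi$-addresses are irrational and have irrational differences. We may also assume that the $\eta_j$ are values of codings of a fixed point $u_0$ of $\varphi$. For $u_0$ we take the address $0$ and $u_0^i=u_0$, so each $\eta_j$ equals its limit value and lies in $\cR$.

Take the ultrafilter of Proposition \ref{prop:separation}, and let $\tilde\xi_j$ be the limit value corresponding to $\xi_j$. By Lemma \ref{lem:exact}, $P(\tilde\xi,\eta)=0$. Apply a derivation $\delta$. Since $\tilde\xi_j-\xi_j$ is negligible and all elements of $\cR$ are moderate,
\[\sum_{j=1}^m\frac{\partial P}{\partial X_j}(\xi,\eta)\,\delta\tilde\xi_j+\sum_{j=1}^rq_j\,\delta\eta_j\]
is negligible. By Proposition \ref{prop:separation}, $\sum_jq_j\delta\eta_j$ is negligible for every $\delta$.

Choose $g_1,\dots,g_e\in\F$, algebraically independent over $\Q(Z)$, such that all $F_{u_0,a}$ are algebraic over $\Q(Z,g_1,\dots,g_e)$. Let $\delta_t$ be a derivation extending $\partial/\partial g_t$. By Lemma \ref{lem:pade}, the $g_t(z)$ are algebraically independent over $\K$. The $\eta_j$ are algebraic over $\K(g_1(z),\dots,g_e(z))$ and algebraically independent over $\K$. By the Jacobian criterion, the matrix $(\delta_t\eta_j)$ has a nonzero $r\times r$ minor. This minor lies in $\cR$, so it is not negligible. By Cramer's rule its product with each $q_j$ is negligible. Hence all $q_j$ vanish, a contradiction.
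\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Remark \ref{rem:normal}, we may assume that each $x_j$ is a coding of one of $u_1,\dots,u_n$, whose $\varphi$-addresses are irrational and have irrational differences. We write $u_l^i$, $c_{l,i}$, $s_l(i)$ for the data \eqref{eq:tower} of $u_l$. Suppose that the $\val{x_j}$ are algebraically dependent over $\M$. By Proposition \ref{prop:disjoint}, they are algebraically dependent over $\Q$.

\smallskip\noindent\textbf{Step 1} (A minimal relation). Let $r\geq1$ be least such that, for some linearly independent integer linear forms $\lambda_1,\dots,\lambda_r$, the numbers $\zeta_t=\lambda_t(\val{x_1},\dots,\val{x_m})$ are algebraically dependent over $\Q$. Let $P$ be a nonzero rational polynomial of least degree vanishing at $\zeta=(\zeta_1,\dots,\zeta_r)$.

Suppose that $\sum_te_t\partial_tP(\zeta)=0$ with $e\in\Q^r\setminus\{0\}$. Then the polynomial $\sum_te_t\partial_tP$ is zero, by minimality of the degree. So $P$ is a polynomial in $r-1$ independent integer linear forms. This contradicts the choice of $r$, or makes $P$ constant if $r=1$. By Proposition \ref{prop:disjoint} we conclude that
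\begin{equation}\label{eq:gradient}
\partial_1P(\zeta),\dots,\partial_rP(\zeta)\ \text{ are linearly independent over }\M.
\end{equation}
Grouping the terms of $\lambda_t$ by class, write
\[\zeta_t=\sum_{l=1}^n\zeta_{t,l},\qquad\zeta_{t,l}=\val{\tau_{t,l}(u_l)}\]
with codings $\tau_{t,l}$. As $\lambda_1\neq0$, the hypothesis implies that some $\zeta_{1,l}$ is irrational.

\smallskip\noindent\textbf{Step 2} (Approximations satisfying the relation). Apply Lemma \ref{lem:exact} for every ultrafilter, and then the covering principle. We get a finite set $Y\subset\A^\Z$ of sequences having $\varphi$-addresses, and elements $y_1^i,\dots,y_n^i\in Y$ for all large $i$, with two properties. First, $y^i_l$ and $u^i_l$ have the same letter at position $0$. Second, the numbers
\[\zeta_{t,l}(i)=\val{\tau_{t,l}T^{s_l(i)}\varphi^i(y_l^i)},\qquad\zeta_t(i)=\sum_l\zeta_{t,l}(i)\]
satisfy $P(\zeta(i))=0$. The addresses are not integers, so $k^i-s_l(i)\to\infty$. By the first property, $\zeta_{t,l}(i)\to\zeta_{t,l}$.

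\smallskip\noindent\textbf{Step 3} (The approximations are eventually constant). Put $\Delta_{t,l}(i)=\zeta_{t,l}(i+1)-\zeta_{t,l}(i)$ and $v_l^i=T^{c_{l,i}}\varphi(y_l^{i+1})$. By \eqref{eq:tower}, the sequences $v_l^i$ and $y_l^i$ have the same letter at position $0$. Hence
\begin{equation}\label{eq:increment}
\Delta_{t,l}(i)=b^{s_l(i)}\bigl(\val{\tau_{t,l}\varphi^i(v_l^i)}-\val{\tau_{t,l}\varphi^i(y_l^i)}\bigr).
\end{equation}
Suppose that some $\Delta_{t,l}(i)$ is nonzero on an infinite set of $i$, and choose an ultrafilter containing this set. The pairs $(v_l^i,y_l^i)$ range over a finite set, so they are constant for almost all $i$. Apply Lemma \ref{lem:leading} to \eqref{eq:increment}, with the substitution $\varphi\times\varphi$ and the coding $(a,a')\mapsto\tau_{t,l}(a)-\tau_{t,l}(a')$. Each $\Delta_{t,l}$ that is nonzero in ${}^*\R$ has the form
\[\Delta_{t,l}=b^{N_{t,l}}(\eta_{t,l}+o(1)),\qquad N_{t,l}(i)=s_l(i)-\sigma_{t,l}k^i-\rho_{t,l},\]
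with $N_{t,l}\in{}^*\Z$, $\eta_{t,l}\in\M\setminus\{0\}$ and $\sigma_{t,l},\rho_{t,l}\in\Q$.

For $l\neq l'$, the difference $N_{t,l}-N_{t,l'}$ is not an ordinary integer. Otherwise, clearing denominators and passing to the limit in $\Z_k$ would show that the addresses of $u_l$ and $u_{l'}$ differ by a rational. Let $N$ be the largest of all the $N_{t,l}$. For each $t$, at most one $l$ contributes to
\[e_t=\lim\nolimits_\omega b^{-N(i)}\bigl(\zeta_t(i+1)-\zeta_t(i)\bigr).\]
Thus the $e_t$ lie in $\M$ and are not all zero. Since $\zeta(i)\to\zeta$, the mean value theorem gives
\[0=\lim\nolimits_\omega b^{-N(i)}\bigl(P(\zeta(i+1))-P(\zeta(i))\bigr)=\sum_te_t\,\partial_tP(\zeta).\]
This contradicts \eqref{eq:gradient}. Therefore $\zeta_{t,l}(i)=\zeta_{t,l}$ for all $t,l$ and all large $i$.

\smallskip\noindent\textbf{Step 4} (Conclusion). Choose $l$ such that $\theta=\zeta_{1,l}$ is irrational. Write $\tau=\tau_{1,l}$, $u=u_l$, $s=s_l$, and let $\kappa$ be the address of $u$. By Step 3,
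\begin{equation}\label{eq:rigid}
\theta=\val{\tau T^{s(i)}\varphi^i(y_l^i)}\quad\text{for all large }i.
\end{equation}
Some $y\in Y$, with address $\mu$ say, occurs here for two indices $j\neq j'$. If both $\kappa-k^j\mu$ and $\kappa-k^{j'}\mu$ were rational, then $\mu$ and $\kappa$ would be rational. So we may assume that the address $s(j)+k^j\mu$ of $u'=T^{s(j)}\varphi^j(y)$ differs from $\kappa$ by an irrational. Note that $\val{\tau(u')}=\theta=\val{\tau(u)}$.

Take the ultrafilter given by Proposition \ref{prop:separation} for $u$ and $u'$. As $Y$ is finite, \eqref{eq:rigid} and \eqref{eq:expansion} show that $\theta\in\cR$. Lemmas \ref{lem:exact} and \ref{lem:pade} now give $V(\tau,u)=\theta=V(\tau,u')$. For any derivation $\delta$, apply Proposition \ref{prop:separation} to $\delta V(\tau,u)-\delta V(\tau,u')=0$. It shows that $\delta\theta$ is negligible, and hence zero.

By \eqref{eq:expansion}, we can write $\theta=\sum_jw_jf_j(z)$, where the $w_j\in\K$ are linearly independent over $\Q(z)$ and the $f_j$ are $\Q(Z)$-linear combinations of power series with coefficients in $\{0,1\}$. By Lemma \ref{lem:pade}, every derivation kills every $f_j$, so the $f_j$ are algebraic over $\Q(Z)$. After multiplication by a nonzero polynomial they have bounded integer coefficients, so they are rational by Fatou's theorem. Hence $\theta\in\K\cap\R=\Q$, a contradiction.
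\end{proof}

In the Thue--Morse system, it is enough for the addresses to be distinct modulo $\Z$.

\begin{theorem}\label{thm:TM}
Let $\varphi(0)=01$, $\varphi(1)=10$, and let $x_1,\dots,x_m\in X_\varphi$. The numbers $\val{x_1},\dots,\val{x_m}$ are algebraically dependent over $\Q$ if and only if, for some $j\neq l$ and $n,n'\in\N$, the sequences $T^nx_j$ and $T^{n'}x_l$ are equal or complementary on $\N$.
\end{theorem}
\begin{proof}
Such a coincidence gives a linear relation. Assume that there is none. Take $k=2$, and choose the data \eqref{eq:tower} for each $x_j$ inside $X_\varphi$.

Consider a point whose address is not a negative integer. For every $i$, its right half begins with the suffix of $\varphi^i(0)$ or $\varphi^i(1)$ of length $2^i-s(i)$, and these lengths tend to infinity. So the address determines the right half up to complement. Shifting if necessary, we deduce that the addresses of the $x_j$ are distinct modulo $\Z$.

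Put $\tau(a)=1-2a$ and $\xi_j=\val{\tau(x_j)}$. Suppose that a nonzero rational polynomial $P$ of least degree vanishes at $\xi$. Then the $p_j=\partial_jP(\xi)$ are not all zero, say $p_1\neq0$. Fix any ultrafilter. Formula \eqref{eq:expansion} reads
\[V(\tau,x_j)=B_j+b^{s_j}WF_j(z),\qquad W(i)=\prod_{t<i}(1-z_t)\asymp1,\]
where $F_j$ is the generating series of the right half of a point of $\tau(X_\varphi)$. No such half is ultimately periodic, so $F_1$ is transcendental by Fatou's theorem. Choose a derivation with $\delta F_1\neq0$. By Lemma \ref{lem:exact}, the sum $\sum_jp_jb^{s_j}W\,(\delta F_j)(z)$ is negligible. Its nonzero terms have orders of magnitude $b^{s_j}z^{n_j}$ with $n_j\in\Z$. These are pairwise different, as the addresses are distinct modulo $\Z$. So the sum is not negligible, a contradiction.
\end{proof}

\section{Substitutions of nonconstant length}

A substitution $\varphi\colon\A\to\A^*$ is \emph{primitive} if, for some $n$, every letter occurs in every $\varphi^n(a)$. As in \cite{Kr}, we assume that $|\varphi^n(a)|\to\infty$. Let $\M'$ be the field generated by the values of codings of quasi-fixed points of all primitive substitutions. A word is \emph{right special} in a subshift if it can be followed there by two different letters.

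\begin{theorem}\label{thm:primitive}
For $1\leq j\leq m$, let $\varphi_j$ be a primitive substitution and let $X_j=\tau_j(X_{\varphi_j})\subset\{0,\dots,b-1\}^\Z$ be infinite. Let $x_j=\tau_j(u_j)$, where $u_j\in X_{\varphi_j}$ is not quasi-fixed. Let $R_j$ be the set of $n$ such that $(x_j)_{[0,n)}$ is right special in $X_j$. If $R_j\cap(R_l+c)$ is finite for all $j\neq l$ and $c\in\Z$, then $\val{x_1},\dots,\val{x_m}$ are algebraically independent over $\M'$.
\end{theorem}

For $m=1$ the condition on the sets $R_j$ is empty. So in such a system, $\val{\tau(u)}$ is algebraic over $\M'$ if and only if $u$ is quasi-fixed. The proof needs Lemma \ref{lem:pade} in several variables. We fix any ultrafilter and keep the notation $z$ and $\K$.

\begin{lemma}\label{lem:several}
Let $\ell_1,\dots,\ell_d\in{}^*\Z$ be positive with $\ell_a\asymp k^i$, and put $t=(b^{-\ell_1},\dots,b^{-\ell_d})$. Let $w_1,\dots,w_r\in\K$, and let $f_1,\dots,f_r\in\Q[[Z_1,\dots,Z_d]]$ converge near $0$. If $\sum_jw_jf_j(t)$ is negligible, then it is zero.
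\end{lemma}
\begin{proof}
Give the monomial $Z^\nu$ the weight $\lim_\omega\nu\cdot\ell/k^i$, which is comparable to its degree. Call $Z^\nu$ and $Z^{\nu'}$ equivalent if $(\nu-\nu')\cdot\ell\in\Z$. Equivalent monomials have equal weights, so the classes are finite. The number $H(n)$ of classes of weight at most $n$ grows at most polynomially.

The group $\{\nu\in\Z^d\mid\nu\cdot\ell\in\Z\}$ is finitely generated. Hence, on a single set in $\omega$, all ratios of values of equivalent monomials are constant powers of $b$. We may therefore collect the terms of a series into one fixed monomial per class without changing its value at $t$. Inequivalent monomials have values of different orders of magnitude. So a nonzero collected series of least weight $e$ has absolute value $z^{e+o(1)}$. In particular, least weights add under multiplication.

After choosing a basis and clearing denominators, we may assume that the $w_j$ lie in ${}^*\Z$, are $O(z^{-C})$, and are linearly independent over $\Q(t)$. Given $L>C+1$, choose $n$ with $r(H(n+L)-H(n))<H(n)$. This is possible by polynomial growth. There is then a nonzero collected polynomial $Q$, supported in weights at most $n$, such that no collected product $Qf_j$ has terms of weight in $(n,n+L]$.

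Let $P_j$ be the part of $Qf_j$ of weight at most $n$, and scale $Q$ so that the $P_j$ have integer coefficients. Then $z^{-n-1}\sum_jw_jP_j(t)$ is an infinitesimal element of ${}^*\Z$, so all $P_j(t)$ vanish. Hence all $P_j$ are zero, and the collected $f_j$ have no terms of weight at most $L$. As $L$ was arbitrary, $f_j(t)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primitive}]
Suppose that the numbers $\xi_j=\val{x_j}$ are dependent. We may assume that no proper subfamily is. A relation $P(\xi)=0$ of least degree then has $\partial_jP(\xi)\neq0$ for all $j$. After clearing denominators, the coefficients of $P$ are rational polynomials in finitely many generators of $\M'$. Passing to powers, we may assume that the underlying quasi-fixed points satisfy equations $v=T^c\psi(v)$.

For each substitution $\psi$ involved, including the $\varphi_j$, the Perron--Frobenius theorem gives exponents $e(i)$ such that $|\psi^{e(i)}(a)|\asymp k^i$ for all letters $a$. Take the alphabets disjoint and let $\ell_a$ be these lengths. For a fixed sequence $y$ and integers $s=O(k^i)$ we have, as in \eqref{eq:expansion},
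\[\val{\tau T^s\psi^e(y)}=B+b^s\sum_a\val{\tau\psi^e(a)}\sum_{n\geq0,\ y_n=a}t_{y_0}\cdots t_{y_{n-1}}\]
with $B\in\K$. This has the form considered in Lemma \ref{lem:several}. So do the coefficients of $P$, because iterating $v=T^c\psi(v)$ gives $v=T^s\psi^e(v)$ with $s=O(k^i)$.

Write $u_j=T^{s_j(i)}\varphi_j^{e_j(i)}(u_j^i)$, where $u_j^i\in X_{\varphi_j}$ and position $s_j(i)$ lies in the image of the letter of $u_j^i$ at $0$. Put $y_j=\lim_\omega u_j^i$ and
\[v_j(i)=T^{s_j(i)}\varphi_j^{e_j(i)}(y_j)\in X_{\varphi_j},\qquad\Delta_j(i)=\val{\tau_j(v_j(i))}-\xi_j.\]
Then $\lim_\omega v_j(i)=u_j$, and the $\Delta_j$ are negligible. Lemma \ref{lem:several} gives $P(\xi+\Delta)=0$, and so
\begin{equation}\label{eq:tangent}
\sum_j(\partial_jP(\xi)+o(1))\Delta_j=0.
\end{equation}

We claim that $\Delta_j\neq0$. We use two standard facts on linear recurrence \cite[Thm.\ 24, Prop.\ 25]{DHS}. For some $C$ and all $n\geq1$, one word of $X_{\varphi_j}$ of length $Cn$ contains all its words of length $2n$, and distinct occurrences of a word of length $n$ in a point of $X_j$ are at least $n/C$ apart. Hence the number of words of $X_{\varphi_j}$ of length $2n$ whose second half is coded by a given word is bounded independently of $n$. So only finitely many points of $X_{\varphi_j}$ have a coding that agrees with $x_j$ on $\N$.

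Runs of equal digits in $X_j$ have bounded length. Thus, if two points of $X_j$ first differ on $\N$ at position $n$, the difference of their values has order $b^{-n}$. If $\Delta_j=0$, then $v_j(i)$ therefore lies in the above finite set for almost all $i$, and so equals its limit $u_j$. Then $u_j$ is a shift of both $\varphi_j^e(y_j)$ and $\varphi_j^{e'}(y_j)$ for some $e<e'$. Hence it is a shift of $\varphi_j^{e'-e}(u_j)$ and is quasi-fixed. This contradiction proves the claim.

It follows that $\Delta_j\asymp b^{-n_j}$, where $n_j(i)\in R_j$ for almost all $i$ and $n_j$ is infinite. By \eqref{eq:tangent}, two of the $\Delta_j$ have the same order of magnitude. So $n_j-n_l=c\in\Z$ for some $j\neq l$, and $R_j\cap(R_l+c)$ is infinite, contrary to the assumption.
\end{proof}

We have no analogue of Lemmas \ref{lem:leading} and \ref{lem:growth} in this setting, but we expect the full result to hold.

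\begin{conjecture}\label{conj}
In Theorem \ref{thm:primitive}, the condition on the sets $R_j$ can be replaced by the linear independence of $1,\val{x_1},\dots,\val{x_m}$ over $\Q$.
\end{conjecture}

\section{Appendix: One-sided automatic systems}

\begin{proposition}
Theorem \ref{intro:A} also holds for points of one-sided $k$-automatic systems, with addresses given by any desubstitution.
\end{proposition}
\begin{proof}
A point $u$ of the one-sided system of $\varphi$ admits data \eqref{eq:tower} with one-sided $u^i$ \cite[Lem.\ 1.3]{BKK}. Extend each $u^i$ arbitrarily to a two-sided sequence $v^i$. Any limit point $v$ of the sequences $T^{s(i)}\varphi^i(v^i)$ has right half $u$ and $\varphi$-address $\sum_ic_ik^i$. If $\tau(u)$ is not $k$-automatic, then neither is $\tau(v)$, so this address is irrational. Since $\val{\tau(u)}=\val{\tau(v)}$, Theorem \ref{thm:main} applies.
\end{proof}

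\begin{thebibliography}{99}

\bibitem{AB} B.~Adamczewski and Y.~Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. (2) \textbf{165} (2007), 547--565.

\bibitem{AF17} B.~Adamczewski and C.~Faverjon, \emph{M\'ethode de Mahler: relations lin\'eaires, transcendance et applications aux nombres automatiques}, Proc. Lond. Math. Soc. \textbf{115} (2017), 55--90.

\bibitem{AF23} B.~Adamczewski and C.~Faverjon, \emph{A new proof of Nishioka's theorem in Mahler's method}, C. R. Math. Acad. Sci. Paris \textbf{361} (2023), 1011--1028.

\bibitem{AF26} B.~Adamczewski and C.~Faverjon, \emph{Linear disjointness and values of Mahler $M$-functions}, arXiv:2611.12396.

\bibitem{AS} J.-P.~Allouche and J.~Shallit, \emph{Automatic sequences}, Cambridge University Press, 2003.

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

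\bibitem{BKLN} Y.~Bugeaud, D.~H.~Kim, M.~Laurent and A.~Nogueira, \emph{On the Diophantine nature of the elements of Cantor sets arising in the dynamics of contracted rotations}, arXiv:2001.00380.

\bibitem{BKK} J.~Byszewski, J.~Konieczny and E.~Krawczyk, \emph{Substitutive systems and a finitary version of Cobham's theorem}, Combinatorica \textbf{41} (2021), 765--801.

\bibitem{DHS} F.~Durand, B.~Host and C.~Skau, \emph{Substitutional dynamical systems, Bratteli diagrams and dimension groups}, Ergodic Theory Dynam. Systems \textbf{19} (1999), 953--993.

\bibitem{Fa} P.~Fatou, \emph{S\'eries trigonom\'etriques et s\'eries de Taylor}, Acta Math. \textbf{30} (1906), 335--400.

\bibitem{Fr} C.~Frougny, \emph{Representations of numbers and finite automata}, Math. Systems Theory \textbf{25} (1992), 37--60.

\bibitem{Kr} E.~Krawczyk, \emph{Quasi-fixed points of substitutive systems}, arXiv preprint, December 2024.

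\bibitem{La} S.~Lang, \emph{Algebra}, revised 3rd ed., Springer, 2002.

\bibitem{Le} C.~Lech, \emph{A note on recurring series}, Ark. Mat. \textbf{2} (1953), 417--421.

\bibitem{LvdP} J.~H.~Loxton and A.~J.~van der Poorten, \emph{Arithmetic properties of certain functions in several variables III}, Bull. Austral. Math. Soc. \textbf{16} (1977), 15--47.

\bibitem{LOW} F.~Luca, J.~Ouaknine and J.~Worrell, \emph{Transcendence of Sturmian numbers over an algebraic base}, arXiv:2308.13657.

\bibitem{Ni} Ku.~Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. 1631, Springer, 1996.

\bibitem{Ph} P.~Philippon, \emph{Groupes de Galois et nombres automatiques}, J. Lond. Math. Soc. \textbf{92} (2015), 596--614.

\bibitem{Ro} J.~Roques, \emph{On the local structure of Mahler systems}, Int. Math. Res. Not. IMRN (2021), 9937--9957.

\end{thebibliography}

\end{document}
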